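\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\bE{\mathbb E}
\newcommand\bP{\mathbb P}
\newcommand\cE{\mathcal E}
\newcommand\cB{\mathcal B}
\newcommand\cG{\mathcal G}
\newcommand\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Charge order in the three-dimensional Coulomb glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the checkerboard order of the Coulomb lattice gas on $\Z^3$ survives weak quenched disorder at low temperature. The disorder may act on the site energies, as in the Efros model, and on the background charges. The proof combines a self-averaging argument of X.~Blanc and M.~Lewin with a Peierls argument, in which the interaction across a contour is removed by screening.
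\end{abstract}

\maketitle

\section{Introduction}

Real crystals contain frozen impurities, and it is a basic problem of statistical mechanics to decide whether an ordered phase can withstand them. For charged particles the problem is made harder by the fact that the interaction is not summable.

In 1975, Imry and Ma~\cite{IM} predicted that the Ising ferromagnet remains ordered in a weak random field in dimensions $d\geq3$, but not for $d=2$. After partial results of Chalker~\cite{Ch} and of Fisher, Fr\"ohlich and Spencer~\cite{FFS}, order in three dimensions was proved by Imbrie~\cite{Im} at zero temperature and by Bricmont and Kupiainen~\cite{BK} at low temperature. Aizenman and Wehr~\cite{AW} ruled it out in the plane. Ding and Zhuang~\cite{DZ} later found a short Peierls argument. The result has since been extended up to the critical temperature~\cite{DLX}, and to ferromagnetic couplings $|x|^{-\alpha}$ with $\alpha>d$~\cite{ABM}. All these works concern summable interactions.

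The Coulomb counterpart of the random field Ising model is the \emph{Coulomb glass} of Efros and Shklovskii~\cite{ES,Ef}, the standard model for localized electrons in a disordered insulator. Simulations in three dimensions show a charge-ordered phase at weak disorder~\cite{GP,SK}. For lattice Coulomb gases \emph{without} disorder, crystalline order was established by Fr\"ohlich, Israel, Lieb and Simon~\cite{FILS}. Their proof uses reflection positivity, which quenched disorder destroys. As far as we know, the existence of the ordered phase has remained open for every positive strength of the disorder, even at zero temperature. The usual Peierls argument fails here, because a contour may carry charge and screen other contours, so that erasing it can raise the energy.

Blanc and Lewin~\cite{BL}, building on~\cite{GS,HLS}, showed how to cut a disordered Coulomb system into pieces in order to construct its thermodynamic limit. They use a lower bound which decouples the pieces for each realization of the disorder, and an upper bound in which additional electrons screen the charges along a cut. The first bound, together with the convergence of the mean, forces the free energy to be self-averaging.

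In this article we prove the existence of the ordered phase. We also make a cut, which follows a Peierls contour. The main point is that \emph{the screening charges then cost less than the energy gained by erasing the contour}. This gives long-range order. Self-averaging, obtained as in~\cite{BL}, turns it into a first-order transition: if $f(\eta)$ is the limiting free energy in a staggered field $\eta$, then
$$f(\eta)\leq f(0)-(1-\delta)|\eta|,$$
where $\delta$ tends to zero with the temperature and the disorder.

Several other ideas are borrowed. In place of the Graf--Schenker inequality used in~\cite{BL}, we insert grounded walls, in the tradition of Onsager, Baxter, and Lieb and Yau~\cite{On,Ba,LY}. Screening an electric field along a surface selected by the pigeonhole principle goes back to~\cite{ACO,SS}. Reversing the disorder together with the spins is the idea of~\cite{DZ}, and the coarse-graining which controls its effect comes from~\cite{Ch,FFS}. We prove the versions that we need.

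\section{Main result}

\subsection{The disordered Coulomb lattice gas}
Let $\Lambda=\{1,\dots,L\}^3$. A configuration is an element $\sigma$ of $\{-1,1\}^\Lambda$, the occupation number of the site $x$ being $(1+\sigma_x)/2$. The checkerboard configuration, the staggered spins and the order parameter are
$$\sigma^0_x=(-1)^{x_1+x_2+x_3},\qquad \tau_x=\sigma^0_x\sigma_x,\qquad \bar\tau=\frac1{L^3}\sum_{x\in\Lambda}\tau_x.$$
The Hamiltonian is
\begin{equation}\label{eq:H}
\boxed{H_L(\sigma)=\frac12\sum_{x\neq y\in\Lambda}\frac{(\sigma_x-z_x)(\sigma_y-z_y)}{|x-y|}-\sum_{x\in\Lambda}(h_x+\eta\sigma^0_x)\,\sigma_x.}
\end{equation}
Here $h_x$ is a random site energy, $z_x$ is a random background charge, and $\eta\in\R$. We assume that the pairs $\xi_x=(h_x,z_x)$ are independent and identically distributed, and that $\xi_x$ and $-\xi_x$ have the same law. We say that the disorder has \emph{strength at most $\eps$} if one of the following holds:
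\begin{itemize}
\item[(D1)] $z_x=0$ and $\bE\exp(h_x^2/\eps^2)\leq2$;
\item[(D2)] $|h_x|\leq\eps$ and $|z_x|\leq\eps$ almost surely.
\end{itemize}
Up to a choice of units, (D1) is the Efros model~\cite{Ef}, with for instance Gaussian, uniform or Bernoulli site energies. Case (D2) is a lattice version of the random nuclear charges of~\cite{BL}. The potential created by such charges is never small, since its variance is of order $L\,\bE(z_x^2)$.

\subsection{Free energy and boundary conditions}
At temperature $T>0$ the free energy is
$$F_L(\eta)=-T\log\sum_\sigma e^{-H_L(\sigma)/T},$$
and $\langle\cdot\rangle_{L,\eta}$ denotes the Gibbs average. At $T=0$ these are the minimum of $H_L$ and the uniform average over its minimizers.

We also consider the system in the grounded container $\Omega_L=(\frac12,L+\frac12)^3$. For a domain $\Omega$, write the Dirichlet Green function of $-\Delta/4\pi$ as $G_\Omega(x,y)=|x-y|^{-1}-r_\Omega(x,y)$. The grounded Hamiltonian includes the interaction with the image charges:
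$$H^D_L(\sigma)=H_L(\sigma)-\frac12\sum_{x,y\in\Lambda}r_{\Omega_L}(x,y)(\sigma_x-z_x)(\sigma_y-z_y).$$
Its free energy and Gibbs average are denoted by $F_L^D(\eta)$ and $\langle\cdot\rangle^D_{L,\eta}$.

\subsection{Existence of the ordered phase}
Our first result involves no symmetry-breaking field.

\begin{theorem}[Long-range order]\label{thm:LRO}
For every $\delta\in(0,1)$ there exist $T_0,\eps_0,L_0>0$ such that
$$\boxed{\bE\,\langle\bar\tau^2\rangle^D_{L,0}\geq1-\delta}$$
whenever $0\leq T\leq T_0$, $L\geq L_0$, and the disorder has strength at most $\eps_0$.
\end{theorem}

The second result concerns the Hamiltonian~\eqref{eq:H} itself, with no container.

\begin{theorem}[First-order transition]\label{thm:transition}
Let $\delta,T_0,\eps_0$ be as in Theorem~\ref{thm:LRO}, with $\eps_0$ small enough. Let $0\leq T\leq T_0$ and let the disorder have strength at most $\eps_0$. There is a deterministic, even, concave function $f$ such that, for all $\eta\in\R$,
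\begin{equation}\label{eq:limit}
\lim_{L\to\infty}\bE\left|\frac{F_L(\eta)}{L^3}-f(\eta)\right|=\lim_{L\to\infty}\bE\left|\frac{F^D_L(\eta)}{L^3}-f(\eta)\right|=0
\end{equation}
and
\begin{equation}\label{eq:kink}
\boxed{f(\eta)\leq f(0)-(1-\delta)|\eta|.}
\end{equation}
In particular $f$ is not differentiable at $0$, and
\begin{equation}\label{eq:spont}
\liminf_{L\to\infty}\bE\,\langle\bar\tau\rangle_{L,\eta}\geq1-\delta\qquad\text{for every }\eta>0.
\end{equation}
\end{theorem}

When $z=0$, Theorem~\ref{thm:transition} also holds at exact half filling, see Remark~\ref{rmk:canonical}.

\section{Electrostatics on the cubic lattice}

Two points of $\Z^3$ are called \emph{neighbors} if their Euclidean distance is one, and \emph{adjacent} if their $\ell^\infty$-distance is one. Until the end of Section~\ref{sec:LRO}, $C$ and $c$ denote positive universal constants.

\subsection{A local form of the energy}
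Let $Q_x$ be the open unit cube centered at $x\in\Z^3$, and extend $G_{Q_x}(\cdot,x)$ by zero outside $Q_x$. Then
$$-\Delta G_{Q_x}(\cdot,x)=4\pi(\delta_x-\gamma_x),$$
where $\gamma_x$ is the harmonic measure of $Q_x$ seen from its center. It is a probability measure on $\partial Q_x$ with bounded density, invariant under the symmetries of the cube. In particular, \emph{if $x$ and $y$ are neighbors, then $\gamma_x$ and $\gamma_y$ agree on their common face}. We set $M=r_{Q_0}(0,0)>0$ and, for $B\subset\Z^3$,
$$\psi_x=\int\psi\,d\gamma_x,\qquad (\varphi,\psi)_B=\frac1{4\pi}\sum_{x\in B}\int_{Q_x}\nabla\varphi\cdot\nabla\psi,\qquad\|\psi\|_B^2=(\psi,\psi)_B.$$
The trace and Poincar\'e inequalities give, for neighbors $x,y$,
\begin{equation}\label{eq:Poincare}
\|\psi-\psi_x\|_{H^1(Q_x)}\leq C\|\psi\|_{\{x\}},\qquad|\psi_x-\psi_y|\leq C\|\psi\|_{\{x,y\}}.
\end{equation}

Let $\Omega$ be either $\Omega_L$ or $\R^3$, with $r_{\R^3}=0$. We omit the subscript $B$ when the integral is over $\Omega$, and $H^1_0(\Omega)$ is the completion of $C_c^\infty(\Omega)$ for $\|\cdot\|$. To $q\in\R^\Lambda$ we associate
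$$\Psi=\sum_{x\in\Lambda}q_x\big(G_\Omega(\cdot,x)-G_{Q_x}(\cdot,x)\big),\qquad\cE_\Omega(q)=\frac12\|\Psi\|^2,\qquad e_x=\|\Psi\|_{\{x\}}^2.$$
The function $\Psi\in H^1_0(\Omega)$ is continuous, it is harmonic in each $Q_x$, and $-\Delta\Psi=4\pi\sum_xq_x\gamma_x$ in $\Omega$. Therefore
\begin{equation}\label{eq:weak}
(\Psi,\psi)=\sum_xq_x\psi_x\qquad\text{for all }\psi\in H^1_0(\Omega),
\end{equation}
and
\begin{equation}\label{eq:dual}
\cE_\Omega(q)=\sup_{\psi\in H^1_0(\Omega)}\Big\{\sum_xq_x\psi_x-\frac12\|\psi\|^2\Big\}.
\end{equation}

\begin{lemma}[Properties of the field energy]\label{lem:energy}
We have
\begin{equation}\label{eq:identity}
\cE_\Omega(q)=\frac12\sum_{x\neq y}\frac{q_xq_y}{|x-y|}-\frac12\sum_{x,y}r_\Omega(x,y)q_xq_y+\frac M2\sum_xq_x^2.
\end{equation}
Moreover:

\noindent$(a)$ $\sum_{x\in\Lambda}\sigma^0_x\psi_x=0$ for all $\psi\in H^1_0(\Omega_L)$, and $\cE_{\R^3}(\sigma^0)\leq CL^2$.

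\noindent$(b)$ If $x,y\in\Lambda$ are neighbors, then $e_x+e_y\geq c(q_x+q_y)^2$.

\noindent$(c)$ For $m\in[-1,1]^\Lambda$ and $z\in\R^\Lambda$ there is a configuration $\sigma'$, equal to $m$ wherever $|m_x|=1$, such that
$$\cE_\Omega(\sigma'-z)\leq\cE_\Omega(m-z)+\frac M2\sum_x(1-m_x^2).$$
\end{lemma}

\begin{proof}
By harmonicity,
$$\Psi_x=\Psi(x)=\sum_{y\neq x}\frac{q_y}{|x-y|}-\sum_yr_\Omega(x,y)q_y+Mq_x.$$
Taking $\psi=\Psi$ in~\eqref{eq:weak} gives~\eqref{eq:identity}.

In $\sum_{x\in\Lambda}\sigma_x^0\gamma_x$ all the interior faces cancel, which proves the first claim of $(a)$. On each of the six sides of $\Omega_L$, the remaining faces can be grouped into neighboring pairs of opposite signs, with at most one face left over. When tested against $\psi\in H^1_0(\R^3)$, a pair contributes at most $C\|\psi\|_{\{x,y\}}$ by the trace and Poincar\'e inequalities. A single face contributes at most $C\|\psi\|$ by the trace and Sobolev inequalities. Hence $|\sum_x\sigma_x^0\psi_x|\leq CL\|\psi\|$, and~\eqref{eq:dual} gives the second claim.

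For $(b)$, insert in~\eqref{eq:weak} a fixed nonnegative bump function supported near the center of the common face of $Q_x$ and $Q_y$. For $(c)$, choose the $\sigma'_x$ at random, independently, with means $m_x$. By~\eqref{eq:identity} and $r_\Omega(x,x)\geq0$, the inequality holds in the mean, hence for some realization.
\end{proof}

By~\eqref{eq:identity}, our two Hamiltonians are
$$\cE_\Omega(\sigma-z)-\sum_x(h_x-Mz_x+\eta\sigma_x^0)\sigma_x-\frac M2\sum_x(1+z_x^2),$$
with $\Omega=\R^3$ and $\Omega=\Omega_L$ respectively. The last sum depends neither on $\sigma$ nor on $\eta$, and it obeys the law of large numbers, so we drop it. We also rename $h-Mz$ as $h$, and $(1+M)\eps$ as $\eps$, which preserves our assumptions. From now on the Hamiltonians are
\begin{equation}\label{eq:Hnew}
\cE_\Omega(\sigma-z)-\sum_x(h_x+\eta\sigma^0_x)\sigma_x,
\end{equation}
and $\eps\leq1/7$. The symbols $\Psi$ and $e_x$ always refer to $q=\sigma-z$ and $\Omega=\Omega_L$. By Lemma~\ref{lem:energy}$(b)$,
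\begin{equation}\label{eq:bond}
e_x+e_y\geq c\qquad\text{for neighbors $x,y$ with }\tau_x\neq\tau_y.
\end{equation}

\subsection{Screening}
The next lemma replaces the configuration in a set $U$ by a checkerboard with a few defects. It recovers the field energy stored in $U$, and it allows us to reverse the charges in any of the components of $\Lambda\setminus U$.

Let $\partial U$ be the set of sites of $U$ adjacent to $\Lambda\setminus U$. For an integer $w\geq4$, we call $U\subset\Lambda$ \emph{$w$-thick} if the following two conditions hold:
\begin{itemize}
\item every site of $U$ has a neighbor in $U$;
\item each $x\in\partial U$ is the first site of a segment $R_x\subset U$ of $w$ consecutive sites parallel to an axis, and no site belongs to more than six of these segments.
\end{itemize}

\begin{lemma}[Screening]\label{lem:screening}
Let $\sigma$ be a configuration, let $U$ be $w$-thick, and let $s:\Lambda\setminus U\to\{-1,1\}$ take equal values at adjacent sites. Let $z'\in[-\eps,\eps]^\Lambda$ satisfy $z'=sz$ outside $U$. For $x\in\partial U$ put
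$$a_x=e_x^{1/2}+|z_x|+\mathbf 1\big(\tau_x\neq s_y\text{ for some }y\in\Lambda\setminus U\text{ adjacent to }x\big),$$
and let
$$K=\sum_{x\in\partial U}(a_x+a_x^3)+\eps|U|.$$
There is a universal $c_1>0$ such that, if $a_x\leq c_1w$ on $\partial U$, then there exists $m\in[-1,1]^\Lambda$ with $m=s\sigma$ outside $U$, $\sum_x(1-m_x^2)\leq CK$, and
\begin{equation}\label{eq:screening}
\Big|\sum_{x\in\Lambda}(m_x-z'_x-\sigma^0_x)\psi_x\Big|\leq\Big(\sum_{x\in\Lambda\setminus U}e_x+CK\Big)^{1/2}\|\psi\|_\Lambda
\end{equation}
for all $\psi\in H^1_0(\Omega_L)$. If $U\setminus\partial U$ contains all the sites of $\Lambda$ adjacent to $\Z^3\setminus\Lambda$, then~\eqref{eq:screening} holds for all $\psi\in H^1(\Omega_L)$.
\end{lemma}

\begin{proof}
\noindent\textit{$(i)$ The charges to be screened.}
Define $\chi$ at the vertices of the cubes $Q_x$, $x\in\Lambda$, by $\chi=s_y$ at the vertices of $Q_y$ for $y\in\Lambda\setminus U$, and $\chi=0$ at all other vertices. This is consistent by the assumption on $s$. Extend $\chi$ multilinearly to each cube. Then $|\chi|\leq1$, $|\nabla\chi|\leq C$, $\chi=s_y$ on $Q_y$ for $y\notin U$, and $\chi=0$ on $Q_x$ for $x\in U\setminus\partial U$.

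In both cases of the statement, $\chi\psi$ and $|\chi|\psi$ belong to $H^1_0(\Omega_L)$. We insert the first function in~\eqref{eq:weak}, the second in Lemma~\ref{lem:energy}$(a)$, and subtract. This gives
\begin{equation}\label{eq:cut}
\sum_{x\notin U}(s_xq_x-\sigma_x^0)\psi_x=\sum_{x\notin U}s_x(\Psi,\psi)_{\{x\}}+\sum_{x\in\partial U}\lambda_x(\psi),
\end{equation}
where
$$\lambda_x(\psi)=(\Psi,\chi\psi)_{\{x\}}+\int\big(\sigma_x^0|\chi|-q_x\chi\big)\psi\,d\gamma_x.$$
If the indicator in $a_x$ vanishes, then $\chi=\tau_x|\chi|$ on $\overline{Q_x}$, and so $\sigma^0_x|\chi|-q_x\chi=z_x\chi$ there. Thus in all cases $|\lambda_x(\psi)|\leq Ca_x\|\psi\|_{H^1(Q_x)}$. Let $b_x=\lambda_x(1)$. By~\eqref{eq:Poincare},
\begin{equation}\label{eq:b}
|b_x|\leq Ca_x,\qquad|\lambda_x(\psi)-b_x\psi_x|\leq Ca_x\|\psi\|_{\{x\}}.
\end{equation}

\medskip

\noindent\textit{$(ii)$ The trial state.}
Start from $s\sigma$ outside $U$ and $\sigma^0$ in $U$. For $x\in\partial U$ with $b_x\neq0$, let $n_x=\lceil6|b_x|\rceil$. If $c_1$ is small enough, then $2n_x\leq w$. Among the first $2n_x$ sites of $R_x$, there are $n_x$ at which $\sigma^0$ has the sign of $b_x$. Call their set $R'_x$, and add $-b_x/n_x$ at each of them.

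Next, for each $x\in U$, choose $\hat x\in U$, equal to $x$ or to a neighbor of $x$, with $\sigma^0_{\hat x}z'_x\leq0$. Add $z'_x$ at $\hat x$. Call the result $m$.

Everything added at a site $y$ has the sign of $-\sigma_y^0$, and the total has modulus at most $6\cdot\frac16+7\eps\leq2$. Hence $m\in[-1,1]^\Lambda$, and
$$\sum_x(1-m_x^2)\leq2\sum_{x\in\partial U}|b_x|+2\eps|U|\leq CK.$$

\medskip

\noindent\textit{$(iii)$ Estimate of the error.}
By~\eqref{eq:cut}, the sum on the left of~\eqref{eq:screening} equals $\sum_{x\notin U}s_x(\Psi,\psi)_{\{x\}}$ plus
$$\sum_{x\in\partial U}\big(\lambda_x(\psi)-b_x\psi_x\big)+\sum_{\substack{x\in\partial U\\ b_x\neq0}}\frac{b_x}{n_x}\sum_{y\in R'_x}(\psi_x-\psi_y)+\sum_{x\in U}z'_x(\psi_{\hat x}-\psi_x).$$
For $y\in R_x'$ we have $|\psi_x-\psi_y|\leq Cn_x^{1/2}\|\psi\|_{R_x}$ by~\eqref{eq:Poincare}. By~\eqref{eq:b} and the bounded overlap of the segments, the modulus of the last display is at most
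$$C\Big(\sum_{x\in\partial U}a_x^2(1+a_x)+\eps^2|U|\Big)^{1/2}\|\psi\|_U\leq CK^{1/2}\|\psi\|_U.$$
The remaining term is bounded by $(\sum_{x\notin U}e_x)^{1/2}\|\psi\|_{\Lambda\setminus U}$. The Cauchy--Schwarz inequality gives~\eqref{eq:screening}.
\end{proof}

\subsection{A bound on the potential}
The following estimate is only needed when the background charges are random.

\begin{lemma}\label{lem:potential}
If $0<T\leq1$ and $|h_y|,|z_y|\leq1/2$ for all $y$, then $\langle|\Psi(x)|\rangle^D_{L,0}\leq C$ for all $x\in\Lambda$.
\end{lemma}

\begin{proof}
We first show that every configuration satisfies
\begin{equation}\label{eq:max}
|\Psi(x)|\leq C+\max_{y\in\Lambda}\big(\sigma_y\Psi(y)-|y-x|\big).
\end{equation}
By symmetry it is enough to bound $\Psi(x)$ from above. Extend $\Psi$, $\sigma$ and $z$ to all of space by odd reflections in the sides of $\Omega_L$. Then $-\Delta\Psi=4\pi\sum_{y\in\Z^3}q_y\gamma_y$ in $\R^3$.

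Let $u$ maximize $\Psi(u)-|u-x|$ over $\R^3$, so that $\Psi\leq\Psi(u)+|\cdot-u|$. Let $R$ be a large constant. On $B(u,2R)$, the function $\Psi$ differs from a harmonic function by the Newtonian potential of the charges in that ball, which is at most $CR^2$ in modulus. Harnack's inequality therefore gives $\Psi\geq\Psi(u)-CR^2$ on $B(u,R)$.

Suppose that $\sigma=-1$ at all sites of $B(u,R)$. Then $q\leq-1/2$ there, and by Gauss's law the mean of $\Psi$ over $\partial B(u,R/2)$ is at least $\Psi(u)+cR^2$. This mean is also at most $\Psi(u)+R/2$, a contradiction for large $R$. So some site $y\in B(u,R)$ has $\sigma_y=1$, and it satisfies $\sigma_y\Psi(y)\geq\Psi(x)+|y-x|-C$. Reflecting $y$ back into $\Lambda$ preserves $\sigma_y\Psi(y)$ and does not increase $|y-x|$. This proves~\eqref{eq:max}.

Reversing $\sigma_y$ increases the energy by at most $-2\sigma_y\Psi(y)+2M+1$. Since $T\leq 1$, the Gibbs probability of $\{\sigma_y\Psi(y)\geq t\}$ is at most $Ce^{-2t}$. By~\eqref{eq:max}, that of $\{|\Psi(x)|\geq C+t\}$ is at most $C\sum_ye^{-2t-2|y-x|}\leq Ce^{-2t}$.
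\end{proof}

\section{Proof of Theorem~\ref{thm:LRO}}\label{sec:LRO}

In this section $\Omega=\Omega_L$, $\eta=0$ and $0<T\leq1$. The case $T=0$ follows by letting $T\to0$ at fixed $L$. We write $H^\xi$ for the Hamiltonian~\eqref{eq:Hnew} and $F(\xi)$ for its free energy. Note that $F(-\xi)=F(\xi)$. The argument has four parts.

\medskip

\noindent$(i)$ We define contours as clusters of large cells in which the field energy is high. Small defects are tolerated in the other cells.

\medskip

\noindent$(ii)$ Using Lemma~\ref{lem:screening}, we erase a contour with a gain proportional to its size, whatever the configuration elsewhere.

\medskip

\noindent$(iii)$ This operation reverses the disorder in some regions. We show that the resulting change of $F$ is smaller than the gain.

\medskip

\noindent$(iv)$ We sum over the contours.

\subsection*{Step 1. Contours}
We use the relative isoperimetric inequality in the following form. If $B\subset\Z^3$ is a rectangular box whose side lengths have ratios at most $6$, and if $E\subset B$, then
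\begin{equation}\label{eq:iso}
\min\big(|E|,|B\setminus E|\big)^{2/3}\leq C\,\#\{\text{pairs of neighbors }x\in E,\ y\in B\setminus E\}.
\end{equation}
This is the usual inequality for a box of $\R^3$, applied to a union of unit cubes.

Let $\ell$ be a large integer and $L\geq\ell$. Divide $\{1,\dots,L\}$ into $N$ intervals with lengths between $\ell$ and $2\ell$. Their products are called \emph{cells} and are indexed by $\cB=\{1,\dots,N\}^3$. The distance between two cells is the $\ell^\infty$-distance between their indices, and connectedness refers to adjacency. For a set $S$ of cells, $\#S$ is its cardinality, and $S^*$ is the set of cells at distance at most one from $S$. We identify a set of cells with the set of their sites when convenient.

A cell $P$ is \emph{good} if
$$\boxed{\sum_{x\in P^*}e_x\leq\ell^{3/2},}$$
and \emph{bad} otherwise. A \emph{contour} is a connected component of the set of bad cells.

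If $P$ is good, then by~\eqref{eq:bond} and~\eqref{eq:iso} there is a sign $s(P)$ such that
\begin{equation}\label{eq:minority}
\big|\{x\in P^*:\ \tau_x\neq s(P)\}\big|\leq C\ell^{9/4}.
\end{equation}
For large $\ell$, $s(P)$ is the majority value of $\tau$ in every cell of $P^*$. Hence adjacent good cells have the same sign.

\begin{lemma}[Geometry of contours]\label{lem:geometry}
$(a)$ Let $S$ be a contour and $W$ a component of $\cB\setminus S$. The cells of $W$ adjacent to $S$ are good and all have the same sign, denoted by $s_W$.

\noindent$(b)$ Unless two given cells $P_1,P_2$ are good and have the same sign, there is a contour $S$ at distance at most $\#S$ from one of them.
\end{lemma}

\begin{proof}
For $(a)$ we use an argument of Tim\'ar~\cite{Ti}. The cells in question are good because $S$ is a component of the bad set. Let $E_\pm$ be the set of edges of the adjacency graph joining $S$ to a cell of $W$ of sign $\pm1$. Since $E_+\cup E_-$ is the set of all edges leaving $W$, a triangle contains zero or two of them. In the second case their endpoints in $W$ are equal or adjacent, so both edges are in $E_+$ or both in $E_-$.

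Every cycle is a sum of triangles modulo $2$. Indeed, diagonal edges can be replaced by paths of neighbors by means of triangles, and the cycles of the grid are generated by unit squares, each of which is a sum of two triangles. Every cycle therefore contains an even number of edges of $E_+$. If $E_+$ and $E_-$ were both nonempty, we could join an edge of each through $W$ and through $S$. This would produce a cycle with exactly one edge in $E_+$.

For $(b)$, we may assume that $P_1$ and $P_2$ are good. Suppose that a contour $S$ separates them, and let $n=\#S$. If $n\geq N$ there is nothing to prove. If $n<N$, the smallest box containing $S$ has all its sides at most $n<N$, so its complement in $\cB$ is connected. This box thus contains $P_1$ or $P_2$, as required.

Suppose now that no contour separates them, and take a path from $P_1$ to $P_2$. Let $P$ be its last cell which is good, has the sign of $P_1$, and is not separated from $P_1$ by any contour. If $P\neq P_2$, the next cell must belong to a contour $S$. Let $P'$ be the cell following the last visit to $S$. The cells $P,P_1,P_2,P'$ lie in the same component of $\cB\setminus S$, so $s(P')=s(P)$ by $(a)$. No other contour separates $P'$ from $P$, since they are joined through $S$. This contradicts the choice of $P$. Hence $P=P_2$.
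\end{proof}

To a contour $S$ we associate the union $A$ of the components $W$ of $\cB\setminus S$ with $s_W=-1$. For any set $A$ of cells, $\xi^A=(h^A,z^A)$ denotes the disorder with its sign reversed in $A$.

\subsection*{Step 2. Erasing a contour}

\begin{lemma}[Peierls estimate]\label{lem:Peierls}
Let $\ell$ be large enough and $\eps\leq\ell^{-2}$. Let $S$ be a contour of $\sigma$ with $n$ cells, and $A$ the associated set. There is a configuration $\sigma'$ which, outside $S^{**}$, equals $-\sigma$ in $A$ and $\sigma$ elsewhere, and which satisfies
\begin{equation}\label{eq:Peierls}
\boxed{H^{\xi^A}(\sigma')\leq H^\xi(\sigma)-4n+2\sum_{x\in S^{**}}|h_x|.}
\end{equation}
\end{lemma}

\begin{proof}
For a site $x$ in a component $W$ of $\cB\setminus S$, put $s_x=s_W$. For $1\leq t\leq\ell$, let $U_t\subset S^{**}$ be the set of sites of $\Lambda$ at $\ell^\infty$-distance at most $t$ from the sites of $S^*$.

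The set $U_t$ is $\ell$-thick. To see this, write it as the union, over $P\in S$, of the boxes obtained by enlarging $P^*$ by $t$ within $\Lambda$. A site of $\partial U_t$ lies on a face of one of these boxes which is interior to $\Lambda$. We let $R_x$ point into that box, perpendicularly to the face. For each of the six orientations, the distinct planes containing such faces are at least $\ell$ apart. Segments with the same orientation are therefore disjoint.

The sets $\partial U_t$ are disjoint and contained in $Y=S^{**}\setminus S^*$. For $x\in\partial U_t$, the indicator in $a_x$ is that of $\tau_x\neq s_x$, and we use this to define $a_x$ on all of $Y$. There are at most $125n$ cells in $Y$. Each is contained in $P^*$ for some good cell $P$ adjacent to $S$ and lying in the same component $W$. Thus $e_x\leq\ell^{3/2}$ on $Y$ and, by~\eqref{eq:minority},
$$|Y|\leq Cn\ell^3,\qquad\sum_{x\in Y}e_x\leq Cn\ell^{3/2},\qquad\big|\{x\in Y:\ \tau_x\neq s_x\}\big|\leq Cn\ell^{9/4}.$$
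It follows that $a_x\leq\ell^{3/4}+2\leq c_1\ell$, and that
$$\sum_{x\in Y}(a_x+a_x^3)\leq C\Big(|Y|\sum_Ye_x\Big)^{1/2}+C\ell^{3/4}\sum_Ye_x+Cn\ell^{9/4}+C\eps|Y|\leq Cn\ell^{9/4}.$$
We can therefore choose $t$ such that $U=U_t$ has $K\leq Cn\ell^{5/4}$.

Apply Lemma~\ref{lem:screening} with $z'=z^A$. Then~\eqref{eq:dual} and Lemma~\ref{lem:energy}$(a)$, $(c)$ provide $\sigma'$, equal to $s\sigma$ outside $U$, with
$$2\cE_{\Omega_L}(\sigma'-z^A)\leq2\cE_{\Omega_L}(\sigma-z)-\sum_{x\in U}e_x+Cn\ell^{5/4}.$$
All the cells of $S$ are bad and $U\supset S^*$, so $\sum_Ue_x\geq n\ell^{3/2}/27$. For large $\ell$, the field energy has decreased by at least $4n$. Finally, $h^A_x\sigma'_x=h_x\sigma_x$ outside $U$, which gives~\eqref{eq:Peierls}.
\end{proof}

\subsection*{Step 3. Control of the disorder}
Fix a cell $P$. Let $\cG_n(P)$ be the set of pairs $(S,A)$ where $S$ is a connected set of $n$ cells at distance at most $n$ from $P$, and $A$ is a union of components of $\cB\setminus S$. There are at most $26n$ such components, so $\cG_n(P)$ has at most $e^{Cn}$ elements.

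\begin{lemma}\label{lem:disorder}
Outside an event of probability at most $p_\ell(\eps)$, we have
\begin{equation}\label{eq:gooddisorder}
\sum_{x\in S^{**}}|h_x|\leq n\quad\text{and}\quad|F(\xi^A)-F(\xi)|\leq n
\end{equation}
for all $n\geq1$ and all $(S,A)\in\cG_n(P)$. Here $p_\ell(\eps)$ depends only on $\ell$ and $\eps$, and it tends to zero as $\eps\to0$.
\end{lemma}

\begin{proof}
Since $\bE\,e^{|h_x|/\eps}\leq C$, the first bound fails for a given $S$ with probability at most $\exp(C\ell^3n-n/\eps)$. The sum over $S$ and $n$ tends to zero with $\eps$. For the second bound we follow~\cite{DZ,FFS}.

\medskip

\noindent\textit{$(i)$ Concentration.}
We have $|\partial F/\partial h_x|\leq1$. In case (D2) we also have $|\partial F/\partial z_x|=|\langle\Psi(x)\rangle^D_{L,0}|\leq C$ by Lemma~\ref{lem:potential}. Let $A,A'$ be two sets of cells, and condition on the disorder outside $A\triangle A'$. By the symmetry of the law, $F(\xi^A)$ and $F(\xi^{A'})$ have the same conditional mean. Reveal the remaining $\xi_x$ one at a time. For each of the two functions, the martingale increments are bounded by $C(|\xi_x|+\eps)$, hence they are conditionally sub-Gaussian with parameter $C\eps$. Therefore
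\begin{equation}\label{eq:concentration}
\bP\big(|F(\xi^A)-F(\xi^{A'})|>t\big)\leq4\exp\Big(-\frac{ct^2}{\eps^2\ell^3\,\#(A\triangle A')}\Big).
\end{equation}

\medskip

\noindent\textit{$(ii)$ Coarse-graining.}
For $2^k\leq N$, divide $\{1,\dots,N\}$ into intervals of length $2^k$, attaching the remainder to the last one. Call their products \emph{$k$-blocks}. For $(S,A)\in\cG_n(P)$, let $A_k$ be the union of the $k$-blocks having more than half of their cells in $A$. In particular $A_0=A$.

Any pair of neighboring cells between $A$ and $\cB\setminus A$ contains a cell of $S$, so there are at most $6n$ such pairs. Applying~\eqref{eq:iso} in each block gives $\#(A\triangle A_k)\leq C2^kn$. Hence
\begin{equation}\label{eq:difference}
\#(A_k\triangle A_{k+1})\leq C2^kn.
\end{equation}
Say that two blocks sharing a face form an \emph{interface} if exactly one of them is in $A_k$. By~\eqref{eq:iso}, their union contains at least $c4^k$ of the above pairs. Thus there are at most $J_k=\lfloor C_2n4^{-k}\rfloor$ interfaces, with $C_2$ universal, and each of them meets $S$. Let $k_n$ be the first $k$ for which $J_k=0$ or there is only one $k$-block. Then $A_{k_n}$ is $\emptyset$ or $\cB$, so $F(\xi^{A_{k_n}})=F(\xi)$.

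We now count the possible sets $A_k$ for $k<k_n$. There is a walk of at most $3n$ steps which starts at $P$ and visits all of $S$. List the interfaces in the order in which it meets them. Measured in blocks and starting from $P$, their successive displacements have total length at most $C(n2^{-k}+J_k)\leq C2^kJ_k$. The number of lists of at most $J_k$ vectors of $\Z^3$ with this bound on the total length is at most $(C2^k)^{3J_k}$. The positions and orientations of the interfaces determine $A_k$ up to complement. Hence, as $(S,A)$ ranges over $\cG_n(P)$, the pair $(A_k,A_{k+1})$ takes at most $\exp(C(k+1)n4^{-k})$ values.

\medskip

\noindent\textit{$(iii)$ Chaining.}
Put $t_k=(1-2^{-1/4})2^{-k/4}n$, so that $\sum_kt_k=n$. Let $k<k_n$. By~\eqref{eq:concentration} and~\eqref{eq:difference}, the probability that $|F(\xi^{A_k})-F(\xi^{A_{k+1}})|>t_k$ for one of these pairs is at most
$$4\exp\Big(C(k+1)n4^{-k}-\frac{cn2^{-3k/2}}{\eps^2\ell^3}\Big)\leq4\exp\Big(-\frac{cn^{1/4}}{\eps^2\ell^3}\Big).$$
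Here we have taken $\eps^2\ell^3$ small and used $4^k\leq C_2n$. Since $k_n\leq C\log(n+1)$, the sum over $k<k_n$ and $n\geq1$ tends to zero with $\eps$. Outside these events, the second bound in~\eqref{eq:gooddisorder} follows by telescoping.
\end{proof}

\subsection*{Step 4. Conclusion}
Let $\xi$ satisfy~\eqref{eq:gooddisorder}, and fix $(S,A)\in\cG_n(P)$. Consider the configurations $\sigma$ for which $S$ is a contour with associated set $A$. Such a $\sigma$ is determined by $\sigma'$ and by its own restriction to $S^{**}$, which has at most $1000\ell^3n$ sites. By~\eqref{eq:Peierls} and~\eqref{eq:gooddisorder}, these configurations have total Gibbs probability at most
$$2^{1000\ell^3n}\,e^{-2n/T}\,e^{(F(\xi)-F(\xi^A))/T}\leq2^{1000\ell^3n}e^{-n/T}.$$
The sum over $\cG_n(P)$ and $n$ is bounded by a quantity $p'_\ell(T)$ which tends to zero with $T$.

By Lemma~\ref{lem:geometry}$(b)$, two given cells $P_1,P_2$ are good and of the same sign with probability at least $1-2p_\ell(\eps)-2p'_\ell(T)$, under the joint law of $(\xi,\sigma)$. On that event, the average of $\tau_x\tau_y$ over $P_1\times P_2$ is at least $1-C\ell^{-3/4}$ by~\eqref{eq:minority}. Averaging over the pairs of cells, we obtain
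$$\bE\,\langle\bar\tau^2\rangle^D_{L,0}\geq1-C\ell^{-3/4}-4p_\ell(\eps)-4p'_\ell(T).$$
We first take $L_0=\ell$ large, and then $\eps_0$ and $T_0$ small. Theorem~\ref{thm:LRO} is proved.\qed

\section{Proof of Theorem~\ref{thm:transition}}

Constants may now depend on $\eta$. The free energies per site at temperatures $0$ and $T$ differ by at most $T\log2$, so it is enough to prove~\eqref{eq:limit} and~\eqref{eq:kink} for $0<T\leq T_0\leq1$.

Lemma~\ref{lem:screening} with $U=\Lambda$ and Lemma~\ref{lem:energy} provide a configuration with $\cE_{\R^3}(\sigma-z)\leq CL^3$. Moreover $0\leq\cE_{\Omega_L}\leq\cE_{\R^3}$ by~\eqref{eq:dual}. Therefore
\begin{equation}\label{eq:apriori}
-CL^3-\sum_{x\in\Lambda}|h_x|\leq F^D_L(\eta)\leq F_L(\eta)\leq CL^3+\sum_{x\in\Lambda}|h_x|.
\end{equation}

\subsection*{Step 1. Self-averaging in the container}
Here we use the scheme of~\cite{BL}. Define
$$f(\eta)=\sup_{k\geq1}\,k^{-3}\,\bE\,F_k^D(\eta),$$
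which is finite by~\eqref{eq:apriori}. Place $\lfloor L/k\rfloor^3$ disjoint cubes $\Lambda_j$ of side $k$ in $\Lambda$. Restrict the supremum in~\eqref{eq:dual} to sums of functions which belong to $H^1_0$ of the corresponding containers. For every realization of the disorder, this gives
$$F_L^D(\eta)\geq\sum_jF^D_{\Lambda_j}(\eta)-\sum_{x\in\Lambda\setminus\bigcup_j\Lambda_j}(|h_x|+C).$$
The $F^D_{\Lambda_j}(\eta)$ are independent. Each has the law of $F_k^D(\eta)$ or of $F^D_k(-\eta)$, and these two laws agree by the symmetry $(\sigma,\xi)\mapsto(-\sigma,-\xi)$. The law of large numbers, followed by the optimization over $k$, shows that the negative part of $X_L=L^{-3}F^D_L(\eta)-f(\eta)$ tends to zero in $L^1$. Since $\bE X_L\leq0$,
$$\bE|X_L|=\bE X_L+2\,\bE[X_L]_-\longrightarrow0.$$
As a limit of even concave functions, $f$ is even and concave.

\subsection*{Step 2. Removing the container}
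We work on the event $\sum_\Lambda|h_x|\leq L^3$. Its complement has probability tending to zero and, by~\eqref{eq:apriori} and the Cauchy--Schwarz inequality, contributes $o(L^3)$ to the expectations.

On this event there is a constant $\kappa$ such that the configurations with $\cE_{\Omega_L}(\sigma-z)\leq\kappa L^3$ carry at least half of the grounded partition function. This follows from~\eqref{eq:apriori}, because there are $2^{L^3}$ configurations. Fix such a $\sigma$. Let $w=\lceil L^{9/10}\rceil$ and, for $w<t\leq2w$, let $U_t$ be the set of sites of $\Lambda$ at $\ell^\infty$-distance at most $t$ from $\Z^3\setminus\Lambda$. For large $L$ it is $w$-thick, with segments pointing towards the nearest wall.

We claim that $e_x^{1/2}\leq CL^{3/4}$ on $\partial U_t$. Take $R=L^{1/2}$, and let $\Psi_1$ be the Newtonian potential of $\sum_{|y-x|\leq2R}q_y\gamma_y$. The potential of $\gamma_y$ has $\|\cdot\|_{\{y'\}}$-norm at most $C(1+|y-y'|)^{-2}$, so $\|\Psi_1\|_{\{y'\}}\leq CR$ for every $y'$. The function $\Psi-\Psi_1$ is harmonic in $B(x,R)$. The mean value property then gives
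$$e_x^{1/2}\leq CR+CR^{-3/2}\big(L^{3/2}+R^{5/2}\big)\leq CL^{3/4}.$$

Choose $t$ with $\sum_{\partial U_t}e_x\leq CL^3/w$. We apply the last assertion of Lemma~\ref{lem:screening} with $U=U_t$, $s=1$ and $z'=z$. The condition $a_x\leq c_1w$ holds for large $L$, and
$$K\leq CL^2+CL^{3/4}L^{21/10}+CwL^2\leq CL^{29/10}.$$
By~\eqref{eq:dual} for $\Omega=\R^3$,
$$\cE_{\R^3}(m-z-\sigma^0)\leq\cE_{\Omega_L}(\sigma-z)+CL^{29/10}.$$
We now use the triangle inequality for $\cE_{\R^3}^{1/2}$ and Lemma~\ref{lem:energy}$(a)$, $(c)$. We obtain a configuration $\sigma'$, equal to $\sigma$ outside $U_{2w}$, with
$$\cE_{\R^3}(\sigma'-z)\leq\cE_{\Omega_L}(\sigma-z)+CL^{29/10}.$$
The map $\sigma\mapsto\sigma'$ is at most $2^{|U_{2w}|}$-to-one. Hence
$$F_L^D(\eta)\leq F_L(\eta)\leq F^D_L(\eta)+CL^{29/10}+2\sum_{x\in U_{2w}}|h_x|.$$
Together with Step 1, this proves~\eqref{eq:limit}.

\subsection*{Step 3. The singularity at $\eta=0$}
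By Jensen's inequality and $|\bar\tau|\geq\bar\tau^2$,
$$\frac{e^{-F_L^D(\eta)/T}+e^{-F_L^D(-\eta)/T}}{e^{-F_L^D(0)/T}}\geq\Big\langle e^{|\eta|L^3|\bar\tau|/T}\Big\rangle^D_{L,0}\geq\exp\Big(\frac{|\eta|L^3}T\langle\bar\tau^2\rangle^D_{L,0}\Big).$$
Thus
$$\min\big(F^D_L(\eta),F^D_L(-\eta)\big)\leq F_L^D(0)-|\eta|L^3\langle\bar\tau^2\rangle^D_{L,0}+T\log2.$$
The sign which achieves the minimum depends on the disorder. By Step 1, however, both terms divided by $L^3$ converge in $L^1$ to $f(\eta)$. Taking expectations and using Theorem~\ref{thm:LRO}, we obtain~\eqref{eq:kink}.

Finally, for all $T\geq0$ the variational principle gives $F_L(0)\leq F_L(\eta)+\eta L^3\langle\bar\tau\rangle_{L,\eta}$. Hence~\eqref{eq:spont} follows from~\eqref{eq:limit} and~\eqref{eq:kink}.\qed

\begin{remark}[Exact half filling]\label{rmk:canonical}
Let $z=0$, let $L$ be even, and impose $\sum_x\sigma_x=0$ in the definitions of $F_L$ and $\langle\cdot\rangle_{L,\eta}$. Then Theorem~\ref{thm:transition} holds with the same $f$. The bounds~\eqref{eq:apriori} remain valid, since $\sigma^0$ is admissible. In Step~2, taking $\psi=1$ in~\eqref{eq:screening} shows that $\sum_xm_x=0$. By~\eqref{eq:identity}, the function $\cE_{\R^3}(m)+\frac M2\sum_x(1-m_x^2)$ is concave along any transfer of charge between two sites. We can therefore move the coordinates with $|m_x|<1$ in pairs, without increasing this function, until at most one of them is left. By parity none is left. This replaces Lemma~\ref{lem:energy}$(c)$ and produces a neutral $\sigma'$.
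\end{remark}

\begin{remark}[Scope]
The thresholds $T_0$ and $\eps_0$ given by the proof are far from optimal. We prove nothing about the loss of order at high temperature or strong disorder. At $\eta=0$, long-range order is established for the grounded container only.
\end{remark}

\end{document}
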